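\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\begin{document}

\title{Kirby Calculus Requires Arbitrarily Many Canceling Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

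\begin{abstract}
We show that there is no universal bound on the number of auxiliary handles that must be present at the same time in $4$-dimensional Kirby calculus. For every $m \geqs 2$ we construct two $m$-component framed links in $S^3$ with diffeomorphic traces such that every sequence of handle moves between them passes through a decomposition with at least $m$ handles of index $1$. The bound is attained, and it holds no matter how many $3$-handles are used. Dually, we obtain diffeomorphic relative $2$-handlebodies that become $2$-equivalent after $k$ stabilizations by $S^2 \times D^2$ if and only if $k \geqs m$. The obstruction is a Borsuk--Ulam theorem for bundles with fiber $\SU(2)$.
\end{abstract}

\maketitle

\section{Introduction}

A framed link in $S^3$ describes a smooth $4$-manifold, its \emph{trace}, which is built from $D^4$ by attaching a $2$-handle along each component. By Cerf theory, links with orientation-preservingly diffeomorphic traces are connected by a finite sequence of \emph{handle moves} \cite{C70,K78,GS99}. By this we mean isotopies, handle slides, and creations or cancellations of pairs of handles of indices $1/2$ or $2/3$. So $1$-handles and $3$-handles may appear along the way, although neither end of the sequence has any. The corresponding stabilization problem asks whether the number of auxiliary handles present at any one time can be bounded by a universal constant, and in particular whether one is always enough.

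One is enough in the best known examples. Distinct knots can have diffeomorphic traces \cite{A77}, and the usual construction of such knots cancels a single $1$-handle in two ways. Gompf standardized the Akbulut--Kirby sphere with a single $2/3$ pair \cite{G91}. The potential counterexamples to the Generalized Property R Conjecture of Gompf, Scharlemann, and Thompson are trivialized by a single $1/2$ pair \cite{GST10}. Boundary connected sums of such examples give nothing more, since the summands can be treated one after the other. To our knowledge, no pair of links with diffeomorphic traces had been shown to require two simultaneous $1$-handles. For Heegaard splittings, the analogous problem was solved by Hass, Thompson, and Thurston, who proved that the genus may have to be doubled \cite{HTT09}.

We show that there is no universal bound. In Theorem~\ref{T:links} we obtain, for every $m \geqs 2$, two $m$-component links $L, L' \subset S^3$ with zero linking matrix and diffeomorphic traces for which
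\[
 \min_{\text{sequences from $L$ to $L'$}} \ \ \max_{\text{stages}} \ \#\{\text{$1$-handles}\} = m.
\]
No condition is imposed on the number of $3$-handles, or on the diffeomorphism induced by the sequence.

The same examples can be turned upside down. Recall that two handlebodies without handles of index greater than $2$ are \emph{$2$-equivalent} if they are related by moves that involve no such handles \cite{BP11}. In Theorem~\ref{T:cobordisms} we obtain diffeomorphic cobordisms $C_R$ and $C_S$ from a closed $3$-manifold to $S^3$, each made of $m$ handles of index $2$, such that
\[
 C_R \mathbin{\natural} k(S^2 \times D^2) \text{ is $2$-equivalent to } C_S \mathbin{\natural} k(S^2 \times D^2) \quad \Longleftrightarrow \quad k \geqs m.
\]

The proof follows the meridians of the $2$-handles in the fundamental group of the boundary. Handle moves act on them by Andrews--Curtis moves, and each auxiliary $1$-handle provides one additional trivial relator, as explained in Section~\ref{S:presentations}. The closest earlier result is the recent counterexample of Sadofschi Costa to the relative Andrews--Curtis conjecture \cite{SC26}. He distinguishes two normally generating pairs of a free product of knot groups by means of a family of $\SU(2)$-representations, extending word maps over a manifold bounded by the parameter space. This belongs to the tradition of Gerstenhaber and Rothaus \cite{GR62}. We also use representations of knot groups and extensions of word maps. His invariant, however, is a degree between manifolds of equal dimension, and it does not apply once a trivial relator is added.

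To go further, we replace $\SU(2)$ with a bundle of groups. A trivial relator then multiplies the obstruction by the Stiefel--Whitney class $w_3$, whose powers can be non-zero. The resulting Borsuk--Ulam theorem is proved in Section~\ref{S:BU}. In Sections~\ref{S:gauge} and~\ref{S:inequivalence} we apply it to two tuples of sections. These are tied together by commutator relations of the type that defines Quinn's $s$-move, see \cite{Q85} and \cite[Section~5]{KKN23}. In Section~\ref{S:links} we realize these relations by links, and in Section~\ref{S:symmetries} we neutralize the self-diffeomorphisms of the boundary.

The links are obtained from an existence argument, and we do not have diagrams for them. Our results do not decide the Generalized Property R Conjecture or the Andrews--Curtis conjecture. Nor do they decide whether diffeomorphic $2$-handlebodies built on $D^4$ are always $2$-equivalent, since the traces of $L$ and $L'$ are.

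\section{Relative presentations}\label{S:presentations}

In this section, we translate handle moves into algebra. Let $\Gamma$ be a group, and let $F_n$ be the free group on $y_1, \ldots, y_n$. A \emph{presentation over $\Gamma$} consists of an integer $n \geqs 0$ and a tuple $P = (w_1, \ldots, w_l)$ of \emph{relators} in $\Gamma * F_n$. Its \emph{excess} is $l-n$. Tuples of elements of $\Gamma$ are regarded as presentations with $n = 0$, and $P \oplus 1^k$ denotes $P$ with $k$ trivial relators appended. We write $P \sim P'$ if $P$ and $P'$ are related by the following moves and their inverses:
\begin{itemize}
 \item[(AC1)] replace $w_i$ by $w_i^{-1}$, or by $w_i w_j$ with $j \neq i$;
 \item[(AC2)] conjugate $w_i$ by an element of $\Gamma * F_n$;
 \item[(AC3)] apply to all relators an automorphism of $\Gamma * F_n$ that is the identity on $\Gamma$;
 \item[(AC4)] add a new generator $y_{n+1}$, together with the relator $y_{n+1}$.
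\end{itemize}
Using (AC1) and (AC2), we can permute the relators, and we can replace by $1$ a relator that lies in the normal closure of the others. Every homomorphism $\Gamma \to \Gamma'$ sends equivalent presentations to equivalent presentations.

Let $M$ be a closed connected oriented $3$-manifold. A \emph{relative handlebody} $C$ on $M$ is obtained from $M \times [0,1]$ by attaching handles of index $1$, $2$, and $3$, in this order, on the side of $M \times \{1\}$. Its $1$-handles and $2$-handles determine a presentation $P(C)$ over $\pi_1(M)$, up to (AC1)--(AC3). The excess of $C$ is that of $P(C)$.

\begin{lemma}\label{L:moves}
If two relative handlebodies $C$ and $C'$ on $M$ of excess $m$ are related by handle moves through handlebodies of excess at most $m+k$, then
\[
 P(C) \oplus 1^k \sim P(C') \oplus 1^k.
\]
\end{lemma}

\begin{proof}
At each stage, append trivial relators until the excess is exactly $m+k$. We check that the class of this padded presentation does not change.

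Isotopies and slides of $1$-handles act by (AC3), those of $2$-handles act by (AC1) and (AC2), and those of $3$-handles do nothing. For a canceling $1/2$ pair, a generator $y$ occurs exactly once in some relator. By (AC3) we can turn this relator into $y$. We then erase $y$ from the other relators by (AC1) and (AC2), and remove it by (AC4). This yields the presentation of the handlebody obtained by cancellation.

For a canceling $2/3$ pair, the attaching sphere of the $3$-handle runs once over the $2$-handle. The rest of this sphere shows that the corresponding relator lies in the normal closure of the others. It can therefore be replaced by $1$, and it becomes part of the padding.
\end{proof}

Now let $W$ be a $4$-manifold with boundary $M$, decomposed into one $0$-handle and $h_i$ handles of index $i$ for $i = 1,2,3$. Removing the $0$-handle and turning the rest upside down gives a relative handlebody on $M$, whose presentation we call the \emph{dual presentation}. Its excess is
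\begin{equation}\label{E:excess}
 h_2 - h_3 = \chi(W) - 1 + h_1.
\end{equation}
Handle moves remain handle moves when they are turned upside down, with the roles of $1/2$ pairs and $2/3$ pairs exchanged.

\section{Central values of fiberwise maps}\label{S:BU}

In this section, we prove the Borsuk--Ulam theorem that we need, by a cup product argument of a standard kind, compare with \cite{FH88}. Cohomology is always taken with coefficients in $\Z/2\Z$.

We identify $G = \SU(2)$ with the group of unit quaternions. Its automorphism group is $\SO(3)$, acting by rotations on imaginary parts. A principal $\SO(3)$-bundle over a space $Y$ has an associated bundle of groups $\bG$ with fiber $G$, and an associated vector bundle $\fg$ of imaginary quaternions. We denote by $\bG^n$ the $n$-fold fiber product over $Y$, and we set $w_3(\bG) := w_3(\fg)$. A \emph{fiberwise map} is a continuous map covering the identity of the base. A point of $\bG^n$ is \emph{central} if all its coordinates are $\pm 1$.

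\begin{proposition}\label{P:BU}
Let $Y$ be a compact connected metrizable space, and let $w = w_3(\bG)$. Suppose that $H^3(Y) = \{0,w\}$ and that $w^d \neq 0$. If $F : \bG^n \to \bG^{d+n}$ is a fiberwise map whose last $n$ coordinates restrict to the identity on some fiber, then $F$ takes a central value.
\end{proposition}

\begin{proof}
By stereographic projection, each of the sections $\pm 1$ of $\bG$ has a neighborhood isomorphic to $\fg$. Let $\delta_\pm \in H^3(\bG)$ be the images of the corresponding Thom classes. The class $\delta_\pm$ restricts to $0$ away from the section $\pm 1$, to $w$ on this section, and to the generator on every fiber. By the Leray--Hirsch theorem, $\delta_+ + \delta_-$ comes from $Y$. Restricting it to the section $+1$ gives
\begin{equation}\label{E:delta}
 \delta_+ + \delta_- = w.
\end{equation}

Let $\chi_j \in H^3(\bG^n)$ be the pullback of $\delta_-$ under the $j$th projection. The square-free monomials in $\chi_1, \ldots, \chi_n$ form a basis of $H^*(\bG^n)$ over $H^*(Y)$. Our assumptions on $F$ and on $H^3(Y)$ therefore imply that $F_{d+j}^* \delta_-$ is either $\chi_j$ or $\chi_j + w$. By Equation~\eqref{E:delta}, there is a sign $\varepsilon_{d+j}$ such that $F_{d+j}^* \delta_{\varepsilon_{d+j}} = \chi_j$. Fixing these $n$ signs, and summing over the remaining ones, we obtain
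\[
 \sum_{\varepsilon_1, \ldots, \varepsilon_d \in \{\pm 1\}} \ \prod_{i=1}^{d+n} F_i^* \delta_{\varepsilon_i} = w^d \chi_1 \cdots \chi_n \neq 0.
\]
Choose signs for which the product is non-zero. Its $i$th factor vanishes on the open set $\{F_i \neq \varepsilon_i\}$, so these open sets cannot cover $\bG^n$. Hence $F$ takes the value $(\varepsilon_1, \ldots, \varepsilon_{d+n})$.
\end{proof}

\section{A gauge group and its generators}\label{S:gauge}

In this section, we construct two tuples of sections, and we find commutator relations between them. Fix $m \geqs 2$ for the rest of the paper. Our convention is $[a,b] = aba^{-1}b^{-1}$.

Write the points of the join of $2m$ copies of $\SO(3)$ as $t_1 h_1 + \ldots + t_{2m} h_{2m}$, with $h_j \in \SO(3)$, $t_j \geqs 0$, and $\sum_j t_j = 1$. The diagonal action of $\SO(3)$ is free. From now on, $Y$ denotes the quotient, and $\bG$ and $\fg$ denote the associated bundles. Their sections are equivariant maps defined on the join. Set
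\[
 Y_+ = \{t_1 + \ldots + t_m \geqs \tfrac12\}, \qquad Y_- = \{t_1 + \ldots + t_m \leqs \tfrac12\}, \qquad X = Y_+ \cap Y_-.
\]
We apply Lemma~\ref{L:Milnor} to $Y$, and to the quotient of the join of the last $m$ factors, which lies in $Y_-$. It shows that $w = w_3(\bG)$ satisfies
\begin{equation}\label{E:Y}
 H^3(Y) = \{0,w\}, \qquad w^{2m-1} \neq 0, \qquad w|_{Y_-} \neq 0.
\end{equation}
Over the open set $U_j = \{t_j > \frac{1}{4m}\}$, the coordinate $h_j$ trivializes $\bG$. The sets $U_1, \ldots, U_m$ cover $Y_+$, and the sets $U_{m+1}, \ldots, U_{2m}$ cover $Y_-$.

Let $\theta_j = \frac{\pi}{4} \min(1, 4m t_j)$. Define a continuous function $\alpha : [0,\frac{\pi}{4}] \to [0,\frac{\pi}{2}]$ by
\[
 \alpha(\theta) = 0 \ \text{ for } \theta \leqs \tfrac{\pi}{6}, \qquad
 \cos \alpha(\theta) = \frac{\cos^2 \theta - \frac12}{\sin^2 \theta} \ \text{ for } \theta \geqs \tfrac{\pi}{6},
\]
and set $\alpha_j = \alpha(\theta_j)$. For $1 \leqs j \leqs 2m$, and for every continuous function $\varphi : X \to \R$, consider the sections
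\begin{align*}
 r_j &= h_j \bigl( \exp(\theta_j \qi) \bigr), \\
 x_j(\varphi) &= h_j \bigl( \exp \bigl( \theta_j (\cos \alpha_j \, \qi + \sin \alpha_j \cos \varphi \, \qj + \sin \alpha_j \sin \varphi \, \qk) \bigr) \bigr)
\end{align*}
of $\bG$, defined over $Y$ and over $X$ respectively. Both are exponentials of continuous sections of $\fg$, because $\theta_j$ vanishes wherever $h_j$ is undefined. In the trivialization over $U_j$ they read
\begin{equation}\label{E:local}
 r_j = \exp(\tfrac{\pi}{4} \qi), \qquad x_j(\varphi) = \exp \bigl( \tfrac{\pi}{4} (\cos \varphi \, \qj + \sin \varphi \, \qk) \bigr).
\end{equation}
At every point of $X$, the quaternions $r_j$ and $x_j(\varphi)$ have the same real part. By the choice of $\alpha$, either they coincide or their product has real part $\frac12$. Lemma~\ref{L:braid} then gives the trefoil relation
\begin{equation}\label{E:braid}
 r_j \, x_j(\varphi) \, r_j = x_j(\varphi) \, r_j \, x_j(\varphi).
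\end{equation}
In particular, $r_j$ and $x_j(\varphi)$ are conjugate in the group that they generate. We write
\[
 s_j = r_{m+j}, \qquad r = (r_1, \ldots, r_m), \qquad s = (s_1, \ldots, s_m).
\]
By Equation~\eqref{E:local}, the tuple $r$ is nowhere central over $Y_+$, and the tuple $s$ is nowhere central over $Y_-$.

Let $\cG$ be the group of sections of $\bG|_X$ generated by the exponentials of continuous sections of $\fg|_X$. Since $X$ is closed, sections of $\fg|_X$ extend to $Y$, and hence so does every element of $\cG$. Let $\cG_+ \subset \cG$ be generated by all $r_j$ and $x_j(\varphi)$ with $j \leqs m$, and let $\cG_- \subset \cG$ be generated by those with $j > m$.

\begin{lemma}\label{L:generation}
The group $\cG$ is perfect, and $\cG_+ = \cG_- = \cG$.
\end{lemma}

\begin{proof}
By symmetry, it is enough to prove that $\cG \subset [\cG_+,\cG_+]$. If $p_1, \ldots, p_m$ is a partition of unity on $X$ subordinate to $U_1, \ldots, U_m$, then
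\[
 \exp(\xi) = \prod_{j=1}^m \exp(p_j \xi / n)^n
\]
for every section $\xi$ of $\fg|_X$ and every $n \geqs 1$. So we only need to treat a section $\gamma$ that is uniformly close to $1$ and is supported in a compact subset of $U_j \cap X$, for some $j \leqs m$.

In $G$, set
\[
 a = \exp(\tfrac{\pi}{4} \qi), \qquad b(t) = \exp \bigl( \tfrac{\pi}{4} (\cos t \, \qj + \sin t \, \qk) \bigr), \qquad c(t) = b(t) b(0)^{-1}.
\]
Then $c(0) = 1$ and $c'(0) \neq 0$. Conjugation by $a$ and by $b(0)$ gives quarter turns about $\qi$ and $\qj$. These generate the rotation group of the cube, which acts irreducibly on $\R^3$. Thus there are words $v_1, v_2, v_3$ in $a$ and $b(0)$ such that the vectors $v_i c'(0) v_i^{-1}$ form a basis. It follows that
\[
 \Phi : \R^3 \to G, \qquad \Phi(\tau_1,\tau_2,\tau_3) = \prod_{i=1}^3 v_i \, c(\tau_i) \, v_i^{-1}
\]
is a local diffeomorphism at $0$.

Define $(\varphi_1,\varphi_2,\varphi_3) = \Phi^{-1}(h_j^{-1} \gamma)$ on $U_j \cap X$, and extend these functions continuously by $0$ to the rest of $X$. Let $\hat{v}_i \in \cG_+$ be the word $v_i$ evaluated at $r_j$ and $x_j(0)$. Then
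\[
 \gamma = \prod_{i=1}^3 \hat{v}_i \, x_j(\varphi_i) \, x_j(0)^{-1} \, \hat{v}_i^{-1}.
\]
Indeed, this holds over $U_j$ by Equation~\eqref{E:local}, and elsewhere both sides are $1$. Finally, $x_j(\varphi_i)$ and $x_j(0)$ are conjugate in $\cG_+$ by Equation~\eqref{E:braid}, so each factor lies in $[\cG_+,\cG_+]$.
\end{proof}

\begin{proposition}\label{P:group}
There is a subgroup $\Gamma \subset \cG$, containing $r_j$, $s_j$, and $x_j(0)$ for all $1 \leqs j \leqs m$, with the following properties:
\begin{enumerate}
 \item $\Gamma$ has a finite generating set, each of whose elements is conjugate in $\Gamma$ to an entry of $r$;
 \item for every $1 \leqs i \leqs m$ there is a relation
 \begin{equation}\label{E:smove}
  r_i \, s_i^{-1} \prod_{l=1}^{n_i} [a_{il}, b_{il}] = 1,
 \end{equation}
 where each $a_{il}$ is conjugate in $\Gamma$ to one of $r_1^{\pm 1}, \ldots, r_m^{\pm 1}$, and each $b_{il}$ is conjugate in $\Gamma$ to one of $s_1^{\pm 1}, \ldots, s_m^{\pm 1}$.
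\end{enumerate}
\end{proposition}

\begin{proof}
Consider all commutators $[a,b]$ as in the statement, with conjugacy taken in $\cG$. They generate a normal subgroup. Modulo this subgroup, the generators of $\cG_+$ commute with those of $\cG_-$, by Equation~\eqref{E:braid}. By Lemma~\ref{L:generation}, the quotient is both abelian and perfect, hence trivial. Our set of commutators is closed under inversion, because $[a,b]^{-1} = [bab^{-1},b^{-1}]$. Therefore $s_i r_i^{-1}$ is a product of such commutators, which gives Equation~\eqref{E:smove} in $\cG$.

These $m$ relations involve finitely many conjugating elements. Since $\cG = \cG_+$, these elements, together with $s_j$ and $x_j(0)$ for $j \leqs m$, lie in a subgroup $\Gamma$ generated by $r_1, \ldots, r_m$ and by finitely many $x_j(\varphi)$ with $j \leqs m$. Property~(1) follows from Equation~\eqref{E:braid}.
\end{proof}

\section{Stable inequivalence}\label{S:inequivalence}

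In this section, we show that fewer than $m$ trivial relators cannot make $r$ equivalent to $s$. For later use, we allow $r$ to be twisted by an \emph{automorphism} $g$ of $\bG|_X$, meaning a fiberwise map that is a group automorphism on each fiber. Such a map sends exponentials to exponentials, so it acts on $\cG$.

\begin{proposition}\label{P:obstruction}
If $g$ is an automorphism of $\bG|_X$ and $0 \leqs k < m$, then $g(r) \oplus 1^k$ and $s \oplus 1^k$ are inequivalent presentations over $\cG$.
\end{proposition}

\begin{proof}
Evaluating the relators of a presentation $P$ over $\cG$ gives a fiberwise map $f_P : \bG^n|_X \to \bG^l|_X$. Call $P$ \emph{extendable} if $f_P$ extends to a fiberwise map $F$ over $Y_-$ that takes no central value. Each move preserves this property:
\begin{itemize}
 \item for (AC1), apply the same operation to the coordinates of $F$;
 \item for (AC2), extend the coefficients of the conjugating word to $Y_-$ in any way, and conjugate a coordinate of $F$ by the resulting map;
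 \item for (AC3), extend the coefficients of the images of $y_1, \ldots, y_n$ to $Y_-$ in any way, and precompose $F$ with the resulting self-map of $\bG^n|_{Y_-}$;
 \item for (AC4), take the product of $F$ with the identity of $\bG|_{Y_-}$.
\end{itemize}
The inverses of (AC1)--(AC3) are compositions of moves of the same types. Moreover, these moves can still be performed after applying (AC4). Hence the property of \emph{becoming extendable after finitely many moves} (AC4) depends only on the equivalence class of a presentation.

The presentation $s \oplus 1^k$ is extendable. So, if the statement fails, then for some $n$ the map
\[
 (y_1, \ldots, y_n) \mapsto (g(r_1), \ldots, g(r_m), 1, \ldots, 1, y_1, \ldots, y_n)
\]
extends from $X$ to a fiberwise map $F_-$ over $Y_-$ without central values. Over $Y_+$, the map
\[
 F_+(y_1, \ldots, y_n) = (r_1, \ldots, r_m, 1, \ldots, 1, y_1, \ldots, y_n)
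\]
has no central values either, and over $X$ we have $F_- \circ g = g \circ F_+$.

Glue $\bG|_{Y_+}$ to $\bG|_{Y_-}$ by $g$. Since $X$ is bicollared in $Y$, the result is a bundle $\bG'$ over $Y$ with structure group $\SO(3)$. The maps $F_\pm$ combine to a fiberwise map $(\bG')^n \to (\bG')^{m+k+n}$ without central values. The class $w_3(\bG')$ has the same restriction to $Y_-$ as $w$, so it equals $w$ by Equation~\eqref{E:Y}. Since $m+k \leqs 2m-1$, we have $w^{m+k} \neq 0$. This contradicts Proposition~\ref{P:BU}.
\end{proof}

\section{Links with diffeomorphic traces}\label{S:links}

In this section, we realize Equation~\eqref{E:smove} by a handlebody whose $1$-handles can be canceled in two ways. Let $V$ be the boundary connected sum of $m$ copies of $S^1 \times D^3$. Its boundary decomposes as
\[
 N = O \cup Q_1 \cup \ldots \cup Q_m,
\]
where $O$ is $S^3$ with $2m$ open balls removed, and where $Q_i = S^2 \times [0,1]$ is the lateral boundary of the $i$th $1$-handle. A framed link
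\[
 A \cup B = A_1 \cup \ldots \cup A_m \cup B_1 \cup \ldots \cup B_m \subset N
\]
is \emph{admissible} if, for every $i$:
\begin{itemize}
 \item the sphere $S^2 \times \{1\} \subset Q_i$ meets $A$ transversely in one point, lying on $A_i$;
 \item the sphere $S^2 \times \{0\} \subset Q_i$ meets $B$ transversely in one point, lying on $B_i$.
\end{itemize}
Attach $2$-handles to $V$ along such a link, call the result $W$, and set $M = \partial W$. Let $R_i, S_i \subset M$ be the framed knots dual to $A_i, B_i$. They are freely homotopic to the meridians of $A_i$ and $B_i$. We use the symbols $R$ and $S$ both for these links and for the corresponding tuples in $\pi_1(M)$.

\begin{lemma}\label{L:cancel}
The manifold $W$ is the trace of two $m$-component framed links $L, L' \subset S^3$, with dual presentations $S$ and $R$ respectively. They are related by handle moves that use no $3$-handles and at most $m$ handles of index $1$.
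\end{lemma}

\begin{proof}
Take the spheres $S^2 \times \{1\}$ as the belt spheres of the $1$-handles. After sliding $B$ over $A$, we can cancel all $1$-handles against the handles attached along $A$, which leaves a link $L \subset S^3$. Upside down, we have attached $2$-handles to $M \times [0,1]$ first along $S$ and then along $R$, and we have canceled the latter against the $3$-handles. So the dual presentation of $L$ is $S$. Using the isotopic spheres $S^2 \times \{0\}$ instead gives $L'$. To pass from $L$ to $L'$, we undo the first cancellation and perform the second.
\end{proof}

We will assemble $A$ and $B$ from many smaller components by band sums.

\begin{lemma}\label{L:band}
Let $\Lambda \subset N$ be an oriented framed link, and let $\gamma$ be an embedded arc joining two distinct components, with interior disjoint from $\Lambda$. There is an oriented framed link $\Lambda'$, obtained by a band sum inside a thin ball $U$ around $\gamma$, with the following property. Suppose that a homomorphism $\rho$ defined on $\pi_1(N \smallsetminus \Lambda)$ kills all framing longitudes, and takes the same value on the positive meridians at the two ends of $\gamma$, based along $\gamma$. Then there is a homomorphism defined on $\pi_1(N \smallsetminus \Lambda')$ that agrees with $\rho$ outside $U$ and kills all framing longitudes.
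\end{lemma}

\begin{proof}
Choose a band compatible with the orientations, and let $a$ be the common value of the two meridians. On $\pi_1(U \smallsetminus \Lambda)$, the homomorphism $\rho$ sends a loop to $a^n$, where $n$ is its total linking number with the two strands. The same rule defines a homomorphism on $\pi_1(U \smallsetminus \Lambda')$. The two agree on the four-punctured sphere, so van Kampen's theorem gives the extension.

The new longitude consists of the parts of the two old longitudes outside $U$, and of two arcs inside $U$. Since $\rho$ kills the old longitudes, the image of the new one is a power of $a$. Its exponent depends only on linking numbers inside $U$, and not on $\rho$. We choose the framing so that this exponent is $0$.
\end{proof}

For an admissible link, we take the base point in $O$, and we denote by $H \subset \pi_1(M)$ the image of $\pi_1(O \smallsetminus (A \cup B))$. We choose the meridians $R_i$ and $S_i$ in $H$.

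\begin{proposition}\label{P:realization}
There are an admissible link and a homomorphism $\rho : \pi_1(M) \to \Gamma$ such that $\rho(H) = \Gamma$, and such that $\rho(R_i)$ and $\rho(S_i)$ are conjugate in $\Gamma$ to $r_i$ and $s_i$ respectively. Moreover, $\pi_1(M)$ surjects onto $\Z^m$.
\end{proposition}

\begin{proof}
First we build a tangle $T_i \subset Q_i$. Place a row of $2 + 4n_i$ points on $S^2 \times \{\frac12\}$, and label them by the successive letters
\[
 r_i, \quad s_i^{-1}, \quad a_{i1}, \ b_{i1}, \ a_{i1}^{-1}, \ b_{i1}^{-1}, \quad \ldots
\]
of Equation~\eqref{E:smove}. Their product is $1$, so they define a homomorphism from the fundamental group of the punctured sphere, based in front of the row, to $\Gamma$.

Above this level, join the points labeled $a_{il}$ and $a_{il}^{-1}$ by a cap passing in front of the strand between them, and continue all other points vertically to $S^2 \times \{1\}$. Below this level, join the points labeled $b_{il}$ and $b_{il}^{-1}$ by a cup passing in front of the strand between them, and continue all other points vertically to $S^2 \times \{0\}$. Thus $T_i$ consists of two vertical arcs and $n_i$ clasps. A cap or a cup imposes only the relation that the two generators it joins are mutually inverse. Hence the homomorphism extends to $\pi_1(Q_i \smallsetminus T_i)$.

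We give the two vertical arcs the \emph{types} $A_i$ and $B_i$. An arc containing a cap receives a type $A_j$, where $a_{il}$ is conjugate to $r_j^{\pm 1}$. An arc containing a cup receives a type $B_j$, where $b_{il}$ is conjugate to $s_j^{\pm 1}$. We orient every arc of type $A_j$ or $B_j$ so that its positive meridian maps to a conjugate of $r_j$ or $s_j$ respectively. Arcs containing a cap have both ends on $S^2 \times \{0\}$, and arcs containing a cup have both ends on $S^2 \times \{1\}$.

Next, as in the construction of symmetric unions \cite{KT57}, we double the pair $(Q_i,T_i)$. This gives a link in $S^1 \times S^2$, whose components inherit types and orientations. We frame it by doubling parallel copies of the arcs. Composing with the folding map extends our homomorphism to the link complement, and kills all framing longitudes.

Take the connected sum of these $m$ copies of $S^1 \times S^2$ along balls in the mirror halves, away from the links. The result is $N$, and the mirror halves make up $O$. For each generator of $\Gamma$ in Proposition~\ref{P:group}(1), add a split $0$-framed unknot in $O$, and send its meridian to that generator. Give it the type $A_j$, where the generator is conjugate to $r_j$. We now have a framed link $\Lambda \subset N$, all of whose components meet $O$, and a homomorphism
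\[
 \rho : \pi_1(N \smallsetminus \Lambda) \to \Gamma
\]
that kills all framing longitudes and maps $\pi_1(O \smallsetminus \Lambda)$ onto $\Gamma$.

Suppose that two distinct components have the same type, and join them by an arc in $O$. The meridians at its ends have conjugate images. By surjectivity, we can make these images equal by inserting a loop of $O \smallsetminus \Lambda$ into the arc. Make the arc embedded, and apply Lemma~\ref{L:band}. The tangles $T_i$ do not change. Surjectivity persists, because finitely many loops in general position miss a thin ball around the arc.

Repeating this step leaves exactly one component of each type, and we name each component after its type. The resulting link is admissible, by the position of the ends of the arcs of $T_i$. Since $\rho$ kills the framing longitudes, it descends to $\pi_1(M)$.

For the last claim, send every positive meridian of type $A_j$ or $B_j$ to the $j$th basis vector of $\Z^m$. This assignment passes through all the steps above, with the same bands and framings.
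\end{proof}

\section{Symmetries of the boundary}\label{S:symmetries}

A sequence of handle moves from $L$ to $L'$ may induce a non-trivial automorphism of $\pi_1(M)$. In this section, we modify the link of Proposition~\ref{P:realization} so that automorphisms can only change $\rho|_H$ by an automorphism of $\bG|_X$. The tool is infection by knots, see for instance \cite{COT04}.

Fix a finite generating set of $H$, and let $\cW \subset H$ be the set of products of at most three generators. For each non-trivial element of $\cW$, choose \emph{two} knots in $O \smallsetminus (A \cup B)$ representing its conjugacy class in $\pi_1(M)$. We take all these knots to be disjoint, and call their union $\eta = \eta_1 \cup \ldots \cup \eta_p$. Crossing changes of $\eta$ can be performed along arcs that miss $A \cup B$, and then they do not affect these conjugacy classes. Since $O$ is a punctured $3$-sphere, we may therefore assume that $\eta$ is an unlink in $O$. Let $E$ be the exterior of $\eta$ in $M$.

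\begin{lemma}\label{L:incompressible}
The boundary of $E$ is incompressible.
\end{lemma}

\begin{proof}
Suppose that the torus around $\eta_u$ has a compressing disc in $E$. A regular neighborhood of the union of this disc with the solid torus around $\eta_u$ is bounded by a sphere. This sphere separates $\eta_u$ from the second knot in the same conjugacy class. A non-trivial element of $\pi_1(M)$ is then conjugate into both factors of a free product decomposition, which is impossible.
\end{proof}

Choose hyperbolic knots $J_1, \ldots, J_p \subset S^3$ whose exteriors $E(J_u)$ are pairwise non-homeomorphic, and are not homeomorphic to any of the finitely many JSJ pieces of the prime summands of $E$. Replace a tubular neighborhood of each $\eta_u$ with $E(J_u)$. We glue the meridian of $J_u$ to the Seifert longitude of $\eta_u \subset O$, and the Seifert longitude of $J_u$ to the meridian of $\eta_u$.

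This operation turns a ball around a spanning disc of $\eta_u$ into another ball, so it does not change $O$ up to diffeomorphism relative to the boundary. Hence $A \cup B$ becomes a new admissible link. We denote the associated objects by $\widehat{W}$, $\widehat{M}$, $\widehat{R}$, and $\widehat{S}$, so that
\[
 \widehat{M} = E \cup E(J_1) \cup \ldots \cup E(J_p).
\]
Abelianizing each group $\Pi_u = \pi_1(E(J_u))$ defines a surjection
\[
 q : \pi_1(\widehat{M}) \to \pi_1(M),
\]
whose kernel is normally generated by the subgroups $[\Pi_u,\Pi_u]$. It sends the meridian of $J_u$ to $\eta_u$. For suitable base paths, it sends $\widehat{R}$ to $R$ and $\widehat{S}$ to $S$.

\begin{lemma}\label{L:rigid}
Every automorphism $\psi$ of $\pi_1(\widehat{M})$ descends along $q$ to an automorphism $\bar{\psi}$ of $\pi_1(M)$, and there is an automorphism $g$ of $\bG|_X$ such that
\[
 \rho(\bar{\psi}(z)) = g(\rho(z)) \qquad \text{for every } z \in H.
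\]
\end{lemma}

\begin{proof}
By Lemma~\ref{L:incompressible}, the prime summands of $\widehat{M}$ are obtained from those of $E$ by gluing in the knot exteriors. The summand containing $E(J_u)$ is closed, irreducible, and Haken, and $E(J_u)$ is one of its JSJ pieces. No other JSJ piece of any summand of $\widehat{M}$ is homeomorphic to $E(J_u)$.

By the Kurosh subgroup theorem, $\psi$ maps the fundamental group of this summand onto a conjugate of the fundamental group of some irreducible summand. An isomorphism between fundamental groups of closed orientable irreducible $3$-manifolds, one of which is Haken, is induced by a homeomorphism \cite{W68}. Homeomorphisms preserve JSJ decompositions up to isotopy, see \cite{AFW15}. It follows that $\psi(\Pi_u)$ is conjugate to $\Pi_u$ for every $u$. Thus $\psi$ preserves the kernel of $q$, and $\bar{\psi}$ is defined. Since the abelianization of $\Pi_u$ is infinite cyclic, $\bar{\psi}(\eta_u)$ is conjugate to $\eta_u^{\pm 1}$.

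The real part of a unit quaternion is invariant under conjugation and inversion. Therefore $\rho(\bar{\psi}(z))$ and $\rho(z)$ have the same real part at every point of $X$, for every $z \in \cW$. By Lemma~\ref{L:traces}, each fiber has an automorphism taking $\rho|_H$ to $\rho \circ \bar{\psi}|_H$. Now $\rho(H) = \Gamma$ contains $r_j$ and $x_j(0)$ for $j \leqs m$, and their imaginary parts are independent over $U_j$. So over $U_j \cap X$ this automorphism is determined by the images of these two sections, which are continuous. It is therefore unique, and it depends continuously on the point of $X$.
\end{proof}

\begin{proposition}\label{P:main}
For every automorphism $\psi$ of $\pi_1(\widehat{M})$ and every $0 \leqs k < m$, the presentations $\psi(\widehat{R}) \oplus 1^k$ and $\widehat{S} \oplus 1^k$ over $\pi_1(\widehat{M})$ are inequivalent.
\end{proposition}

\begin{proof}
Apply $\rho \circ q$. The image of $\widehat{S}_i$ is conjugate to $s_i$. By Lemma~\ref{L:rigid}, the image of $\psi(\widehat{R}_i)$ is $g(\rho(R_i))$, which is conjugate in $\cG$ to $g(r_i)$. An equivalence would thus give $g(r) \oplus 1^k \sim s \oplus 1^k$ over $\cG$, contradicting Proposition~\ref{P:obstruction}.
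\end{proof}

\section{Lower bounds for canceling pairs}\label{S:bounds}

In this section, we deduce the two results announced in the Introduction.

\begin{theorem}\label{T:links}
For every $m \geqs 2$ there are framed links $L, L' \subset S^3$, each with $m$ components and zero linking matrix, such that:
\begin{enumerate}
 \item their traces are diffeomorphic, and are related by handle moves that use no $3$-handles and at most $m$ handles of index $1$;
 \item every sequence of handle moves from $L$ to $L'$ passes through a decomposition with at least $m$ handles of index $1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{L:cancel} to $\widehat{W}$. This gives the links and point~(1). Each linking matrix is an $m \times m$ presentation matrix of $H_1(\widehat{M};\Z)$. This group surjects onto $\Z^m$, so both matrices vanish.

Consider a sequence of handle moves from $L$ to $L'$ with at most $k$ handles of index $1$ at every stage. We can view it as a sequence of decompositions of $\widehat{W}$. The first one has dual presentation $\widehat{S}$. The last one is the image of the decomposition given by $L'$ under some self-diffeomorphism of $\widehat{W}$, so its dual presentation is $\psi(\widehat{R})$ for some automorphism $\psi$ of $\pi_1(\widehat{M})$. Since $\chi(\widehat{W}) = m+1$, Equation~\eqref{E:excess} bounds the excess by $m+k$ at every stage. Lemma~\ref{L:moves} gives
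\[
 \widehat{S} \oplus 1^k \sim \psi(\widehat{R}) \oplus 1^k,
\]
and Proposition~\ref{P:main} forces $k \geqs m$.
\end{proof}

For a framed link $R$ in a closed $3$-manifold $M$, let $C_R$ denote the relative handlebody on $M$ with one $2$-handle for each component. Then $C_R \mathbin{\natural} k(S^2 \times D^2)$ is obtained by adding a split $0$-framed unlink with $k$ components.

\begin{theorem}\label{T:cobordisms}
For every $m \geqs 2$ there are a closed connected oriented $3$-manifold $M$ and framed $m$-component links $R, S \subset M$ such that:
\begin{enumerate}
 \item $C_R$ and $C_S$ are cobordisms from $M$ to $S^3$, diffeomorphic relative to $M$;
 \item every sequence of handle moves from $C_R$ to $C_S$ passes through a decomposition with at least $m$ handles of index $3$;
 \item $C_R \mathbin{\natural} k(S^2 \times D^2)$ and $C_S \mathbin{\natural} k(S^2 \times D^2)$ are $2$-equivalent relative handlebodies if and only if $k \geqs m$.
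\end{enumerate}
Both lower bounds remain valid if $R$ is replaced by its image under any self-diffeomorphism of $M$.
\end{theorem}

\begin{proof}
Take $\widehat{M}$, $\widehat{R}$, and $\widehat{S}$, and drop the hats. By Lemma~\ref{L:cancel}, both $C_R$ and $C_S$ are diffeomorphic, relative to $M$, to the complement of an open ball in $W$. This proves point~(1).

A sequence of handle moves starting from $C_R$, with at most $k$ handles of index $3$ at every stage, has excess at most $m+k$ throughout, by invariance of the Euler characteristic. A $2$-equivalence starting from $C_R \mathbin{\natural} k(S^2 \times D^2)$ has constant excess $m+k$. In either case, Lemma~\ref{L:moves} gives $R \oplus 1^k \sim S \oplus 1^k$, so $k \geqs m$ by Proposition~\ref{P:main}. The same proposition covers the image of $R$ under a self-diffeomorphism.

It remains to see that $m$ stabilizations suffice. In the $3$-sphere obtained from $M$ by surgery on $R$, the exterior of $S$ coincides with the exterior of $B$ in $N$. The spheres $S^2 \times \{0\} \subset Q_i$ meet this exterior in disjoint discs. These are bounded by the meridians of the $B_i$, which are the framing curves of the $S_i$. Hence $S$ is a $0$-framed unlink in this $3$-sphere. By sliding $S$ over $R$, we can therefore turn $C_{R \cup S}$ into $C_R \mathbin{\natural} m(S^2 \times D^2)$. Symmetrically, we can turn it into $C_S \mathbin{\natural} m(S^2 \times D^2)$.
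\end{proof}

\appendix

\section{Cohomology of Milnor's spaces}\label{A:Milnor}

In this appendix, we justify Equation~\eqref{E:Y}. Let $Z_n$ be the quotient of the join of $n$ copies of $\SO(3)$ by the diagonal action. The union of $Z_1 \subset Z_2 \subset \ldots$ is Milnor's model for $B\SO(3)$ \cite{M56}, and
\[
 H^*(B\SO(3)) = (\Z/2\Z)[w_2,w_3].
\]

\begin{lemma}\label{L:Milnor}
The class $w_3^{n-1}$ is non-zero in $H^*(Z_n)$. If $n \geqs 3$, then $H^3(Z_n) = \{0,w_3\}$.
\end{lemma}

\begin{proof}
The join of $n$ path-connected spaces is $(2n-2)$-connected. Hence restriction from $B\SO(3)$ to $Z_n$ is an isomorphism in degrees up to $2n-2$, which gives the second claim.

For the first one, let $F^n \subset H^*(B\SO(3))$ be the kernel of the restriction to $Z_n$. By Rothenberg and Steenrod \cite{RS65}, there is a spectral sequence of algebras with
\[
 E_2^{*,*} = \operatorname{Ext}^{*,*}_{H_*(\SO(3);\Z/2\Z)}(\Z/2\Z,\Z/2\Z), \qquad E_\infty^{n,*} = F^n/F^{n+1}.
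\]
The Pontryagin algebra of $\SO(3)$ is exterior on generators of degrees $1$ and $2$, see \cite[Section~3.D]{H02}. So $E_2$ is polynomial on two classes $z_2 \in E_2^{1,1}$ and $z_3 \in E_2^{1,2}$. It has the same Poincar\'e series as $H^*(B\SO(3))$, and therefore $E_2 = E_\infty$. The only non-zero class of degree $3$, namely $w_3$, is represented by $z_3$. Thus $w_3^{n-1}$ is represented by $z_3^{n-1} \neq 0$ in $F^{n-1}/F^n$, and it does not belong to $F^n$.
\end{proof}

\section{Quaternion identities}\label{A:quaternions}

Here we record the two elementary facts about unit quaternions that were used above.

\begin{lemma}\label{L:braid}
If $a,b \in G$ satisfy $\Re a = \Re b$ and $\Re(ab) = \frac12$, then $aba = bab$.
\end{lemma}

\begin{proof}
We have $ab + b^{-1}a^{-1} = 1$, so $aba = a - b^{-1}$. Likewise, $bab = b - a^{-1}$. These agree because $a + a^{-1} = b + b^{-1}$.
\end{proof}

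\begin{lemma}\label{L:traces}
If two tuples in $G$ give the same real part to every product of at most three entries, then they differ by an automorphism of $G$.
\end{lemma}

\begin{proof}
We have $\Re(ab) = \Re a \Re b - \langle \Im a, \Im b \rangle$. Similarly, $\Re(abc)$ is the sum of $-\det(\Im a, \Im b, \Im c)$ and of terms involving only real parts and inner products. Hence the imaginary parts of the two tuples have the same Gram matrix and the same triple determinants. The first fact provides an orthogonal map sending one tuple of vectors to the other. If the vectors span $\R^3$, the second fact shows that this map is a rotation. Otherwise, it can be chosen to be one.
\end{proof}

\end{document}
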